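# Einstein–Maxwell metrics on connected sums of four-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** LeBrun proved that the 4-manifold underlying any compact Kähler surface carries a Riemannian solution of the Einstein–Maxwell equations. He conjectured that there are many compact solutions unrelated to Kähler geometry. We prove that every indefinite connected sum of copies of $\mathbb{CP}^2$, $\overline{\mathbb{CP}}{}^2$ and $S^2\times S^2$ carries a non-Einstein solution with positive scalar curvature. We also show that such summands can be added to several families of Kähler surfaces. Infinitely many of the resulting manifolds admit neither an Einstein metric nor an almost-complex structure. Up to homeomorphism, this decides the existence problem for all but two simply connected non-spin smooth 4-manifolds.

## 1. Introduction

A metric $g$ on a closed oriented 4-manifold is *Einstein–Maxwell* if there is a 2-form $F$ with
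$$dF=0,\qquad d{\star}F=0,\qquad [\mathrm{Ric}+F\circ F]_0=0 .$$
The last equation says $\mathrm{Ric}_0=-2F^+\circ F^-$. So if $b_+=0$ or $b_-=0$, every Einstein–Maxwell metric is Einstein. We call the manifold *indefinite* if $b_+,b_-\ge1$.

### Previous results

LeBrun [L1, Theorem 3], using [AP, CLW, Sh], proved that the 4-manifold underlying any compact complex surface of Kähler type is Einstein–Maxwell. He conjectured that there are "plenty of compact solutions that in no sense arise from Kähler geometry". Further solutions were found on ruled surfaces [L2, L3, KT], but these are conformally Kähler.

Einstein metrics are solutions with $F=0$, and many new ones appeared in 2026. Ozuch [O2] and Li–Sun [LS] constructed them on $m(S^2\times S^2)$ and on infinitely many non-spin manifolds; see also [BL, CS]. Li and Sun proved that a closed simply connected 4-manifold with an effective $T^2$-action has a toric Einstein metric if and only if $\chi\ge3|\tau|$. All Einstein 4-manifolds satisfy the Hitchin–Thorpe inequality $2\chi\ge3|\tau|$.

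As far as I know, every closed 4-manifold previously known to be Einstein–Maxwell either admits an Einstein metric or is finitely covered by a Kähler surface.

### New results

**Theorem A.** *Each of the manifolds*
$$k\,\mathbb{CP}^2\,\#\,l\,\overline{\mathbb{CP}}{}^2\quad(k,l\ge1),\qquad\qquad m(S^2\times S^2)\quad(m\ge1)$$
*carries a non-Einstein Einstein–Maxwell metric with positive scalar curvature and an effective isometric $T^2$-action.*

Take $k$ and $l$ even, with $l>5k+4$. The manifold then has no Einstein metric, since $2\chi+3\tau=4+5k-l<0$. It has no almost-complex structure in either orientation, since it is simply connected and $b_\pm$ are even. This proves LeBrun's conjecture in a strong form.

Write $X(k,l,m)=X\,\#\,k\,\mathbb{CP}^2\,\#\,l\,\overline{\mathbb{CP}}{}^2\,\#\,m(S^2\times S^2)$.

**Theorem B.** *Let $X$ be a product of two closed oriented surfaces, an elliptic surface $E(n)$ with $n\ge2$, or a smooth surface of degree at least $5$ in $\mathbb{CP}^3$. Then $X(k,l,m)$ carries a non-Einstein Einstein–Maxwell metric for all $k,l,m\ge0$ with $l+m\ge1$. For products other than $T^4$, the condition $l+m\ge1$ is not needed.*

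**Corollary C.** *Let $M$ be a closed simply connected smooth 4-manifold.*

1. *Suppose $M$ is non-spin and not homeomorphic to $2\,\mathbb{CP}^2$ or $3\,\mathbb{CP}^2$. Then $M$ is homeomorphic to an Einstein–Maxwell manifold if and only if it is indefinite or $b_2=1$.*
2. *If $M$ is spin and $2\chi\ge3|\tau|$, then $M$ is homeomorphic to an Einstein–Maxwell manifold.*
3. *$M$ is homeomorphic to a manifold with a non-Einstein Einstein–Maxwell metric of positive scalar curvature if and only if $M$ is indefinite and is either non-spin or of signature zero.*
4. *$M$ has a non-Einstein Einstein–Maxwell metric with an effective isometric $T^2$-action if and only if it is diffeomorphic to a manifold in Theorem A.*

On the two exceptions in (1), the problem is the existence of an Einstein metric, which I do not decide. Nor do I treat spin manifolds with $2\chi<3|\tau|$, or arbitrary Kähler surfaces $X$ in Theorem B.

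### Method

At a point where $F^+\neq0$ we glue in a scalar-flat Kähler ALE space whose Kähler form matches $F^+$. The Ricci form of that space creates points where $F^-\ne0$. At such a point the construction can be repeated with the *opposite* orientation. The key step is Proposition 6. It shows that, under a symmetry assumption, the ALE spaces are nondegenerate for the full Einstein–Maxwell system, and not only among Kähler metrics.

The gluing scheme follows the pattern of the Kähler constructions of Arezzo–Pacard [AP]; see also [Ha]. Gursky–Viaclovsky [GV] used the Burns metric and symmetry in a similar way for another equation. The gauge is the one used in [O1]. For Einstein metrics, such gluings are obstructed in general [Bi, O1].

## 2. The equations

We work on connected oriented 4-orbifolds with finitely many singular points, each modelled on $\mathbb R^4/\pm1$. Tensors and equations are understood in uniformising charts. We write $\delta=-\operatorname{div}$, $\delta^*V=\frac12\mathcal L_Vg$ and $\Delta=\delta d$. Variation formulas are those of [Be, §1.K].

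A *configuration* $u=(g,\alpha,\beta,\lambda)$ consists of a metric, two **closed** 2-forms and a constant. Let $\alpha\circ\beta$ be the symmetric part of $\alpha_{ik}g^{kl}\beta_{lj}$. We call $u$ a *solution* if
$$\mathcal E(u):=\mathrm{Ric}-\tfrac s2g+\lambda g+\alpha\circ\beta=0,\qquad \alpha^-=0,\qquad\beta^+=0. \tag{1}$$
Then $\alpha\circ\beta$ is trace-free, $s=4\lambda$, and $g$ is Einstein–Maxwell with $F=\alpha+\beta/2$. If $\alpha$ and $\beta$ are both nonzero at some point, then $g$ is not Einstein. A constant scalar curvature Kähler (cscK) metric gives the solution $(g,\omega,\rho_0,s/4)$, where $\rho_0$ is the primitive part of the Ricci form [L1].

The system (1) is preserved by three operations:

* replacing $(\alpha,\beta)$ by $(c\alpha,c^{-1}\beta)$;
* reversing the orientation and exchanging $\alpha$ with $\beta$;
* rescaling to $u^\sigma=(\sigma^{-2}g,\ \sigma^{-2}\alpha,\ \beta,\ \sigma^2\lambda)$.

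For any configuration, the Bianchi identity gives $\delta\mathcal E(u)=\delta(\alpha\circ\beta)$. We also have the identity [L2, §1]
$$\nabla\cdot(\alpha^+\circ\beta^-)=\beta^-(\nabla\cdot\alpha^+)+\alpha^+(\nabla\cdot\beta^-).$$
Since $d\alpha^+=-d\alpha^-$ and $d\beta^-=-d\beta^+$, it follows that
$$\text{every term of }\delta\mathcal E(u)\text{ contains a factor }\alpha^-,\ \nabla\alpha^-,\ \beta^+\text{ or }\nabla\beta^+. \tag{2}$$

Fix a smooth configuration $u$. For $v=(h,a,b,\mu)$, with $a,b$ closed 2-forms and $\mu\in\mathbb R$, put
$$\Psi_u(v)=\Big(\mathcal E(u+v)+\delta^*_{g+h}\delta_gh,\ \ \pi^-_g\pi^-_{g+h}(\alpha+a),\ \ \pi^+_g\pi^+_{g+h}(\beta+b)\Big).$$
Here $\pi^\pm$ are the projections onto $\Lambda^\pm$. This map is compatible with the three operations above. Its derivative at $0$ has the form
$$L_uv=\big(Ph+a\circ\beta+\alpha\circ b+\mu g+\cdots,\ \ a^-+\cdots,\ \ b^++\cdots\big), \tag{3}$$
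where the dots are terms of order zero in $h$, and
$$2Ph=\nabla^*\nabla h-\nabla d\operatorname{tr}h-(\Delta\operatorname{tr}h+\delta\delta h)g .$$

The operator $P$ is formally self-adjoint. For $|\xi|=1$, the symbol of $2P$ is
$$h\mapsto h+(\operatorname{tr}h)\,\xi\otimes\xi-(\operatorname{tr}h-h(\xi,\xi))g .$$
If this vanishes, evaluation on $(\xi,\xi)$ gives $h(\xi,\xi)=0$. Taking the trace gives $\operatorname{tr}h=0$, and then $h=0$. So $P$ is elliptic.

Fix $\gamma\in(0,1)$. We take $(h,a,b)$ in $C^{3,\gamma}\times C^{2,\gamma}\times C^{2,\gamma}$, and $\Psi_u(v)$ in $C^{1,\gamma}\times C^{2,\gamma}\times C^{2,\gamma}$. For closed forms we have $d{\star}a=-2da^-$ and $d{\star}b=2db^+$. The Schauder estimates for $P$ and $d+\delta$, with interpolation for the coupling terms, therefore give
$$\|v\|_{U'}\le C\big(\|L_uv\|_U+\|v\|_{C^0(U)}\big)\qquad(U'\Subset U). \tag{4}$$

Now let $M$ be compact, and let a compact group $G$ act effectively on $M$, preserving the orientation and $u$. We restrict $\Psi_u$ and $L_u$ to $G$-invariant tensors. Put $b_G(M)=\dim H^2(M;\mathbb R)^G$.

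**Lemma 1.** *The operator $L_u$ is Fredholm of index $b_G(M)+1$. If $\Psi_u(v)=0$ and $|h|_g$ is below a universal constant, then $u+v$ is a smooth solution.*

*Proof.* Up to a compact operator, $L_u$ is the map $v\mapsto(Ph,a^-,b^+)$. The operator $P$ has index $0$ on invariant tensors. By Hodge theory, $a\mapsto a^-$ maps the closed forms onto the anti-self-dual forms, and its kernel is the space $\mathcal H^+$ of self-dual harmonic forms. Likewise $b\mapsto b^+$ is onto, with kernel $\mathcal H^-$. Taking invariant parts and counting $\mu$ gives the index.

Suppose $\Psi_u(v)=0$. For small $h$, the projection $\pi_g^\pm$ is injective on $\Lambda^\pm_{g+h}$, so the last two equations of (1) hold for $u+v$. By (2), $V=\delta_gh$ satisfies $\delta_{g+h}\delta_{g+h}^*V=0$. Integration by parts gives $\delta^*_{g+h}V=0$, and hence $\mathcal E(u+v)=0$.

For small $h$, the first component of $\Psi_u(v)=0$ is a quasilinear elliptic system for $h$. The forms $\alpha+a$ and $\beta+b$ are harmonic for $g+h$. Smoothness follows by bootstrapping. ∎

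We call a $G$-invariant solution $u$ **regular** if $L_u$ is onto. By Lemma 1, this is equivalent to $\dim\ker L_u\le b_G(M)+1$. The three operations preserve regularity.

From now on, $S=O(r^\nu)$ means $|\nabla^jS|\le C_jr^{\nu-j}$ for all $j\geq 0$.

**Lemma 2.** *Let $u$ be a smooth solution on a ball about $0\in\mathbb R^4$. Suppose $L_uv=0$ on the punctured ball, with $h,a=O(r^{-3/2})$ and $b=O(r^{-7/2})$. Then $v$ extends smoothly over $0$.*

*Proof.* All three tensors are integrable, and $h\in L^2$. Cutting off a test function at radius $\varrho$ produces an error $O(\varrho^{4-2-3/2})$ in the first equation of (3). So $L_uv=0$ holds on the whole ball in the sense of distributions.

A test 1-form can be written near $0$ as $d\ell+\varphi$, with $\ell$ a linear function and $|\varphi|\le Cr$. Since $b$ is closed away from $0$, we have $\int_{r=\varrho}b\wedge d\ell=0$. Also $\int_{r=\varrho}b\wedge\varphi=O(\varrho^{1/2})$. Thus $db=0$ as a distribution, and likewise $da=0$.

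By (3), $a^-$ and $b^+$ are of order zero in $h$. If $h\in H^j_{loc}$, ellipticity of $d+\delta$ therefore gives $a,b\in H^j_{loc}$. Ellipticity of $P$ then gives $h\in H^{j+2}_{loc}$. Induction from $j=0$ finishes the proof. ∎

## 3. Three ALE models

The first model is the Eguchi–Hanson space $B_{EH}$. It is the minimal resolution of $\mathbb C^2/\Gamma$ with $\Gamma=\{\pm1\}$. It carries a $U(2)$-invariant Ricci-flat Kähler metric with potential $r^2+O(r^{-2})$, where $r=|z|$.

The other two models have $\Gamma=\{1\}$. For $n=1,2$, let
$$B_n=\big(\mathbb C\times(\mathbb C^2\setminus0)\big)/\mathbb C^*,\qquad (y_0,y_1,y_2)\sim(c^{-1}y_0,\,cy_1,\,c^ny_2).$$
The map $(z_1,z_2)=(y_0y_1,\ y_0^ny_2)$ identifies the complement of $\{y_0=0\}$ with $\mathbb C^2\setminus0$. Put $q_1=[0:1:0]$ and $q_2=[0:0:1]$. Then $B_1$ is the blow-up of $\mathbb C^2$. The space $B_2$ is a weighted blow-up whose only singular point is $q_2$, of type $\mathbb C^2/\pm1$.

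In each model, let $E$ denote the exceptional curve. The model retracts onto $E$.

The metrics in the next lemma are not new. For $n=1$ the metric is Burns's. For $n=2$ it comes from the ansatz of [L4] with a double centre; see [AR] for general weighted blow-ups. We verify directly the properties that we need.

**Lemma 3.** *$B_n$ has a scalar-flat Kähler metric that is invariant under the diagonal torus and has potential $r^2+n\log r^2+O(1)$ at infinity. Its Ricci form $\rho$ has an invariant primitive of size $O(r^{-3})$ near infinity. Moreover $\rho$ is nonzero at $q_1$ and at $q_2$.*

*Proof.* Put $Q_i=|z_i|^2$. Define $t>0$ and $\Phi$ on $\mathbb C^2\setminus0$ by
$$Q_1+Q_2(1+t)^{n-1}=1/t,\qquad \Phi=Q_1(1+nt)+Q_2(1+t)^n-n\log t, \tag{5}$$
and let $\omega=\frac i2\partial\bar\partial\Phi$. The first equation says that the expression for $\Phi$ is stationary in $t$. At infinity $1/t=r^2+O(1)$, which gives the expansion of $\Phi$.

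*Positivity.* Put $A=t^{-2}+(n-1)Q_2(1+t)^{n-2}$ and $\zeta=(z_1,\,(1+t)^{n-1}z_2)$. Differentiating (5) gives
$$t_{\bar j}=-\zeta_j/A,\qquad (\Phi_{i\bar j})=\operatorname{diag}\big(1+nt,\,(1+t)^n\big)-\tfrac nA(\bar\zeta_i\zeta_j).$$
Eliminating $Q_1$ by (5) gives
$$A-\frac{nQ_1}{1+nt}-nQ_2(1+t)^{n-2}=\frac A{1+nt}.$$
Hence $\det(\Phi_{i\bar j})=(1+t)^n$. A Hermitian rank-one perturbation of a positive matrix is positive if its determinant is positive. So $\omega$ is Kähler, and $\rho=-n\,i\partial\bar\partial\log(1+t)$. This has a primitive of the stated size.

*Scalar curvature.* By the same identity, $\det(\Phi_{i\bar j})$ times the $(1,0)$-gradient of $\log(1+t)$ is a constant multiple of $A_1z_1\partial_1+A_2z_2\partial_2$, where
$$A_1=(1+t)^{n-1}/A,\qquad A_2=(1+nt)(1+t)^{n-2}/A.$$
So $s=0$ is equivalent to $\partial_{Q_1}(Q_1A_1)+\partial_{Q_2}(Q_2A_2)=0$. This holds because
$$d(Q_1t)=Q_2A_2\,dQ_1-Q_1A_1\,dQ_2 .$$

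*Extension over $E$.* The function $\hat t=|y_0|^2t$ solves
$$\hat t\,|y_1|^2+\hat t\,|y_2|^2(|y_0|^2+\hat t)^{n-1}=1.$$
By the implicit function theorem it extends to a smooth positive function on $\mathbb C\times(\mathbb C^2\setminus0)$. Therefore
$$\Phi-n\log|y_0|^2=|y_1|^2(|y_0|^2+n\hat t)+|y_2|^2(|y_0|^2+\hat t)^n-n\log\hat t$$
is a smooth potential in each of the charts $y_1=1$ and $y_2=1$. In either chart, the determinant of its complex Hessian is a positive constant times $(|y_0|^2+\hat t)^n$. So $\omega$ extends as a Kähler form, and $\rho|_E=-n\,i\partial\bar\partial\log\hat t$.

On $E$ we have $\hat t=1-|y_2|^2+\cdots$ near $q_1$, and $\hat t=1-|y_1|^2/n+\cdots$ near $q_2$. So $\rho\ne0$ at both points. ∎

Thus each model $B$ carries a solution $u_B=(g_B,\omega_B,\rho_B,0)$. Writing $(g_0,\omega_0)$ for the flat structure, near infinity we have
$$g_B=g_0+O(r^{-2}),\qquad \omega_B=\omega_0+d\,O(r^{-1}),\qquad \rho_B=d\,O(r^{-3}). \tag{6}$$

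We use two standard facts from weighted elliptic theory [LM, Ba].

* Let $\mathcal A$ be a homogeneous constant-coefficient elliptic system of order $j$ on $\mathbb R^4$. Suppose that near infinity $S=O(r^\nu)$ and $\mathcal AS=O(r^{\nu'-j})$, with $\nu'<\nu$ and $\nu'\notin\mathbb Z$. Then, up to $O(r^{\nu'})$, $S$ is a finite sum of terms with degrees in $(\nu',\nu]$. Each term is a homogeneous polynomial or a derivative, of order $\ge 0$, of the fundamental solution. Here $\log r$ counts as having degree $0$.
* If $\psi=O(r^{-3/2})$ on $B$, then $\Delta\phi=\psi$ has a solution $\phi=O(r^{1/2})$.

**Lemma 4.** *The following hold on each model $B$.*

(a) *A closed 2-form $a=O(r^{-3/2})$ with $\int_Ea=0$ has a primitive $\eta=O(r^{-1/2})$.*

(b) *If $\eta=O(r^{-1/2})$ and $d\eta$ is self-dual or anti-self-dual, then $d\eta=0$.*

(c) *If $W=O(r^{-1/2})$ and $\delta\delta^*W=0$, then $\delta^*W=0$.*

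(d) *If $\phi=O(r^{1/2})$ and $\delta\delta(\nabla d\phi)''=0$, then $(\nabla d\phi)''=0$. Here $''$ denotes the $J$-anti-invariant part.*

*Proof.* (a) The form $a$ is exact, because $B$ retracts onto $E$. Since $H^2(S^3/\Gamma;\mathbb R)=0$, radial integration from $r=1$ gives a primitive of size $O(r^{-1/2})$ on the end. Since $H^1(S^3/\Gamma;\mathbb R)=0$, it differs there from a global primitive by the differential of a function. Cut off that function.

In (b)–(d), the operator differs from its flat version by terms that gain a factor $r^{-2}$. So the first fact above applies.

(b) The fundamental solution of $d+\delta$ has degree $-3$, so $d\eta=O(r^{-11/4})$. Then $\int|d\eta|^2=\pm\lim_{R\to\infty}\int_{r=R}\eta\wedge d\eta=0$.

(c) The fundamental solution of $\delta\delta^*$ has degree $-2$, so $W=O(r^{-3/2})$. Integration by parts gives $\delta^*W=0$.

(d) In flat space, $\delta(\nabla d\phi)''=\frac12d\Delta\phi$, so the flat operator is $\frac12\Delta^2$. Hence $\phi=c_0+c_1\log r+O(r^{-1/2})$. The flux of $\delta(\nabla d\phi)''$ through $\{r=R\}$ vanishes by the divergence theorem, and it tends to $4\pi^2c_1/|\Gamma|$. So $c_1=0$. Now multiply the equation by $\phi-c_0$ and integrate by parts twice. ∎

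On a compact Kähler surface, (b)–(d) hold by integration by parts alone.

Call a compact group $H$ with $\Gamma\subset H\subset U(2)$ **admissible** for $B$ in the following cases.

* $B=B_n$: the group $H$ is diagonal and, for some $N\ge2$, contains every $\operatorname{diag}(\xi_1,\xi_2)$ with $\xi_1^N=\xi_2^N=1$.
* $B=B_{EH}$: the group $H$ contains $\operatorname{diag}(1,\xi)$ for some $\xi\ne1$.

An admissible group acts on $B$ by holomorphic isometries.

**Lemma 5.** *Let $H$ be admissible for $B$. Let $\psi=O(r^{-3/2})$ be an $H$-invariant $\bar\partial$-closed $(0,1)$-form with values in $T^{1,0}B$. Then $\psi=\bar\partial Y$ with $Y=O(r^{-1/2})$.*

*Proof.* Replacing $H$ by its diagonal subgroup, we may assume that $H$ is diagonal. The model is covered by two standard torus-invariant charts. One is $U_1\cong\mathbb C^2$, and the other is $U_2\cong\mathbb C^2$ or $\mathbb C^2/\pm1$. Coordinates on $U_1$ are
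$$(x,y)=(z_1,\ z_2/z_1^n)\ \text{ on }B_n,\qquad (x,y)=(z_1^2,\ z_2/z_1)\ \text{ on }B_{EH}.$$
We have $U_1\cap U_2=\{y\ne0\}$, and both $x$ and $1/y$ are holomorphic on $U_2$. The fields $x\partial_x$ and $y\partial_y$ generate the torus action, so they are globally holomorphic.

Solve the $\bar\partial$-equation on each chart and average over $H$. The two solutions differ on the overlap by an invariant holomorphic field
$$\sum_{i\ge0,\ j\in\mathbb Z}x^iy^j\,(c_{ij}\,x\partial_x+c'_{ij}\,y\partial_y)+\sum_{j\in\mathbb Z}e_j\,y^j\partial_x .$$
All terms with $j\ge0$ extend to $U_1$. The terms of the first sum with $j<0$ extend to $U_2$. The remaining terms are handled by symmetry.

* On $B_n$, some element of $H$ acts by $(x,y)\mapsto(\xi x,y)$ with $\xi\ne1$. So all $e_j$ vanish.
* On $B_{EH}$, some element acts by $(x,y)\mapsto(x,\xi y)$ with $\xi\neq1$. So $e_{-1}=0$. The coordinates on $U_2$ are $(xy^2,1/y)$, so $y^j\partial_x$ extends to $U_2$ for $j\le-2$.

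Thus the cocycle splits. After averaging, $\psi=\bar\partial Y_0$ with $Y_0$ invariant.

It remains to control the growth. Pull $Y_0$ back to $\mathbb C^2\setminus0$, and multiply it by a radial cutoff $\chi$ that vanishes near $0$ and equals $1$ near infinity. Then $\bar\partial(\chi Y_0)$ is a $\bar\partial$-closed form on $\mathbb C^2$ of size $O(r^{-3/2})$. Convolve it with the Bochner–Martinelli kernel, which has degree $-3$, and average over $H$. This gives an invariant field $Y_1=O(r^{-1/2})$ with $\bar\partial Y_1=\bar\partial(\chi Y_0)$.

The field $Z=\chi Y_0-Y_1$ is entire and invariant, and it lifts holomorphically to $B$:

* For $B_n$, invariance forces $Z=f_1z_1\partial_1+f_2z_2\partial_2$ with $f_1,f_2$ entire.
* For $B_{EH}$, invariance under $-1$ gives $Z(0)=0$. So $Z$ lifts to the blow-up of $\mathbb C^2$ and descends to its quotient $B_{EH}$.

Take $Y=Y_0-Z$, which equals $Y_1$ near infinity. ∎

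## 4. The linearised equations at a Kähler metric

**Proposition 6.**

(a) *Let $H$ be admissible for a model $B$. Let $v=(h,a,b,0)$ be $H$-invariant, with $h,a=O(r^{-3/2})$ and $b=O(r^{-7/2})$. If $L_{u_B}v=0$ and $\int_Ea=0$, then $v=0$.*

(b) *Let $X$ be a compact cscK surface with holomorphic tangent sheaf $\Theta$. Let $G$ be a compact group of holomorphic isometries with $H^1(X,\Theta)^G=0$. Assume that*
$$3\int|df|^2>s\int f^2\quad\text{whenever } f\ne0,\ \ \int f=0,\ \ (\nabla df)''=0. \tag{7}$$
*Then $(g,\omega,\rho_0,s/4)$ is regular. Condition (7) is automatic if $s\le0$.*

*Proof.* For (b), it suffices to show that an invariant $v=(h,a,b,\mu)\in\ker L_u$ vanishes if $[a]=0$ and $\int\operatorname{tr}h=0$. Indeed, these are $b_G(X)+1$ linear conditions. We treat (a) and (b) together. All decay statements refer to (a).

*Step 1: the gauge term vanishes.* Along $u+tv$, the last two equations of (1) hold up to $O(t^2)$. By (2), the linearisation of $\mathcal E$ in the direction $v$ is therefore divergence-free. So $V=\delta h$ satisfies $\delta\delta^*V=0$, and $\delta^*V=0$ by Lemma 4(c). Then
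$$\int|V|^2=\int\langle h,\delta^*V\rangle=0,$$
since the boundary term at radius $R$ is $O(R^{-1})$. Thus $\delta h=0$, and $v$ solves the linearisation of (1).

*Step 2: fixing the symplectic form.* By Lemma 4(a), or because $[a]=0$, we have $a=d(\iota_{W_1}\omega)$ for some vector field $W_1=O(r^{-1/2})$. We make $W_1$ invariant by averaging. Then
$$\tilde v=v-\mathcal L_{W_1}u=(\tilde h,0,\tilde b,\mu)$$
also solves the linearisation of (1).

The trace-free $J$-invariant part of $\tilde h$ has the form $\omega\circ\varphi$ with $\varphi\in\Lambda^-$. The derivative of $\pi^-_{g+t\tilde h}\omega$ at $t=0$ is a nonzero multiple of $\varphi$, so $\varphi=0$. Hence
$$\tilde h=fg+\kappa,\qquad\kappa=\kappa'',\qquad f,\kappa=O(r^{-3/2}).$$
In case (b), $\int f=0$.

*Step 3: the anti-invariant part of the Ricci equation.* The metrics $g_t=g(e^{t\kappa}\cdot,\cdot)$ are almost Kähler, with fundamental form $\omega$ and almost-complex structure $J_t=Je^{t\kappa}$. The configuration
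$$(e^{tf}g_t,\ \omega,\ \beta+t\tilde b,\ \lambda+t\mu)$$
solves (1) up to $O(t^2)$. The composition of $\omega$ with a $g_t$-anti-self-dual form is $J_t$-invariant. So $\mathrm{Ric}(e^{tf}g_t)$ is $J_t$-invariant up to $O(t^2)$. The conformal change formula now gives
$$\tfrac d{dt}\big|_0\,\mathrm{Ric}(g_t)''=(\nabla df)'', \tag{8}$$
where the anti-invariant part on the left is taken with respect to $J_t$.

Let $D\kappa=\frac d{dt}|_0N_{J_t}$ be the linearised Nijenhuis tensor. We claim that
$$\tfrac d{dt}\big|_0\,\mathrm{Ric}(g_t)''=2c\,D^*D\kappa \tag{9}$$
for a universal constant $c>0$.

To see this, use Blair's formula (see [AD]). An almost Kähler metric satisfies $s=s^\nabla-c|N|^2$. Here $s^\nabla\omega^2$ is a constant multiple of $\rho^\nabla\wedge\omega$, and $\rho^\nabla$ is the curvature form of the Hermitian connection on the anticanonical bundle. Compactly supported variations through $\omega$-compatible metrics leave the volume form and $\int s^\nabla$ unchanged. The variation of $\int s$ in such a direction $\kappa_1$ is $-\int\langle\mathrm{Ric}'',\kappa_1\rangle$. So, at each $g_t$, the integral $\int\langle\mathrm{Ric}'',\kappa_1\rangle$ equals $c$ times the variation of $\int|N|^2$ in the direction $\kappa_1$.

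Apply this to a smooth family of compactly supported $J_t$-anti-invariant tensors $\kappa_1(t)$, and differentiate at $t=0$. Since $N$ and $\mathrm{Ric}''$ vanish at $t=0$, we obtain
$$\int\big\langle\tfrac d{dt}\big|_0\mathrm{Ric}(g_t)'',\,\kappa_1\big\rangle=2c\int\langle D\kappa,D\kappa_1\rangle .$$
This proves (9).

Next, $\mathcal L_{\nabla f}J=2J(\nabla df)''$. Diffeomorphisms preserve integrability, so $D(\nabla df)''=0$. By (8) and (9),
$$\int|(\nabla df)''|^2=2c\int\langle D\kappa,\,D(\nabla df)''\rangle=0 .$$
Hence $D^*D\kappa=0$, and pairing with $\kappa$ gives $\int|D\kappa|^2=0$. The boundary terms in these two integrations are $O(R^{-3})$ and $O(R^{-1})$. We have shown that
$$(\nabla df)''=0,\qquad D\kappa=0 .$$

*Step 4: $f=0$ and $\mu=0$.* In case (a), $\mu=0$ by hypothesis. The field $\nabla^{1,0}f$ is holomorphic and decays, so it vanishes by the theorems of Hartogs and Liouville on $\mathbb C^2$. Since $f$ decays, $f=0$.

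In case (b), linearising $s=4\lambda$ gives
$$3\Delta f-sf+\delta\delta\kappa=4\mu .$$
Multiply by $f$ and integrate. Since $\int f=0$ and $\langle\kappa,\nabla df\rangle=0$, we get $3\int|df|^2=s\int f^2$. So $f=0$ by (7). Integrating the equation then gives $\mu=0$.

*Step 5: $\kappa$ is a Lie derivative of $g$.* Regard $\dot J=J\kappa$ as a $T^{1,0}$-valued $(0,1)$-form. It is invariant, and $D\kappa=0$ says that it is $\bar\partial$-closed. By Lemma 5, or because $H^1(X,\Theta)^G=0$, there is a real vector field $Y=O(r^{-1/2})$ with $\dot J=\mathcal L_YJ$. Since $\dot J$ is compatible with $\omega$, the form $\mathcal L_Y\omega$ has type $(1,1)$.

Choose $\phi=O(r^{1/2})$ such that $W_2=Y-\nabla\phi$ is divergence-free. Then $\mathcal L_{W_2}\omega=d(\iota_{W_2}\omega)$ is primitive of type $(1,1)$, hence anti-self-dual. By Lemma 4(b) it vanishes. Therefore
$$(\dot J,0)-\mathcal L_Y(J,\omega)=(0,\,-\mathcal L_{\nabla\phi}\omega)=(0,\,-2i\partial\bar\partial\phi).$$

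This is a variation of the Kähler potential. It preserves the scalar curvature to first order, because $\mu=0$ and $s$ is constant. At a cscK metric, the linearised scalar curvature is a nonzero multiple of the Lichnerowicz operator $\delta\delta(\nabla d\phi)''$. Lemma 4(d) therefore gives $(\nabla d\phi)''=0$, that is, $\mathcal L_{\nabla\phi}J=0$.

So $\mathcal L_{W_2}J=\dot J$ and $\mathcal L_{W_2}\omega=0$. It follows that $\kappa=\mathcal L_{W_2}g$.

*Step 6: conclusion.* We now have $h=\mathcal L_{W_1+W_2}g$ and $\delta h=0$. By Lemma 4(c), $h=0$. Then $a$ is self-dual, so $a=0$ by Lemma 4(b). Finally, $b$ is anti-self-dual and $\omega\circ b=0$, so $b=0$. ∎

## 5. Gluing

Let $u=(g,\alpha,\beta,\lambda)$ be a regular $G$-invariant solution on a compact orbifold $M$. Let $p$ be a point with finite orbit and with $\alpha(p)\ne0$. After replacing $(\alpha,\beta)$ by $(c\alpha,c^{-1}\beta)$, we can choose oriented normal coordinates $x\in\mathbb C^2/\Gamma$ at $p$ in which $\alpha(p)=\omega_0$. The lifts to $\mathbb C^2$ of the stabiliser of $p$ form a group $H\subset U(2)$.

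**Theorem 7.** *Suppose that $B$ is a model with the same group $\Gamma$, and that $H$ is admissible for $B$. Let $M'$ be obtained from $M$ by equivariantly replacing a neighbourhood of each point of $Gp$ by a copy of $B$. Then for all small $\varepsilon>0$, $M'$ carries a regular $G$-invariant solution $u'_\varepsilon$. As $\varepsilon\to0$,*

* *$u'_\varepsilon\to u$ locally uniformly on $M\setminus Gp$;*
* *$(u'_\varepsilon)^\varepsilon\to u_B$ locally uniformly on $B$.*

*Proof.*

*Approximate solution.* The radial Poincaré lemma gives, near $p$,
$$g=g_0+O(|x|^2),\qquad\alpha=\omega_0+d\,O(|x|^2),\qquad\beta=d\,O(|x|), \tag{10}$$
with $H$-invariant primitives. Identify $x=\varepsilon z$ and put $r_\varepsilon=\varepsilon^{2/3}$. Define a configuration $u_\varepsilon$ on $M'$ as follows.

* On $|x|\le r_\varepsilon$, take $(\varepsilon^2g_B,\varepsilon^2\omega_B,\rho_B,\lambda)$.
* On $r_\varepsilon\le|x|\le2r_\varepsilon$, use a cutoff $\chi(|x|/r_\varepsilon)$ to interpolate between the metrics, and between the primitives, given by the scaled version of (6) and by (10).
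* Do the same along the orbit $Gp$, and take $u$ everywhere else.

The two forms of $u_\varepsilon$ are closed, and $u_\varepsilon$ is $G$-invariant. On annuli $|x|\sim\sigma$ with $\varepsilon\ll\sigma\ll1$, we have in every $C^j$ norm
$$(u_\varepsilon)^\sigma=(g_0,\omega_0,0,0)+O(\sigma+\varepsilon^2/\sigma^2). \tag{11}$$

*Norms.* Fix a small $r_0>0$. Define a $G$-invariant weight $w$ by $w=\varepsilon$ on $|x|\le\varepsilon$, by $w=|x|$ on $\varepsilon\le|x|\le r_0$, and by $w=r_0$ elsewhere.

For $y\in M'$ and $\sigma=w(y)$, consider a ball about $y$ of fixed small radius for the metric of $(u_\varepsilon)^\sigma$. On these balls, $(u_\varepsilon)^\sigma$ has bounded geometry in orbifold charts, with all derivatives bounded, uniformly in $y$ and $\varepsilon$. Define
$$\|v\|=|\mu|+\sup_y\ \sigma^{3/2}\,\big\|(\sigma^{-2}h,\ \sigma^{-2}a,\ b)\big\|_{C^{3,\gamma}\times C^{2,\gamma}\times C^{2,\gamma}},$$
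where the Hölder norms are taken on these rescaled balls. For an element $(e,e_-,e_+)$ of the target, use
$$\sup_y\ \sigma^{3/2}\,\big\|(e,\ \sigma^{-2}e_-,\ e_+)\big\|_{C^{1,\gamma}\times C^{2,\gamma}\times C^{2,\gamma}}.$$

Write $\Psi=\Psi_{u_\varepsilon}$ and $L_\varepsilon=L_{u_\varepsilon}$. The error $\Psi(0)$ is supported where $w\le2r_\varepsilon$. By (11), its rescaled size on the transition annulus is $O(\varepsilon^{2/3})$. Further inside, the only error is $\lambda\varepsilon^2 g_B$, whose rescaled size is $O(w^2)$. Since $r_\varepsilon^{3/2}=\varepsilon$, we get
$$\|\Psi(0)\|\le C\varepsilon^{5/3}. \tag{12}$$

The map $\Psi$ is a smooth function of the jets of $v$, and it commutes with rescaling. On each rescaled ball, $v$ has size at most $C\varepsilon^{-3/2}\|v\|$. So, when this quantity is small,
$$\|D\Psi(v)-L_\varepsilon\|\le C\varepsilon^{-3/2}\|v\|. \tag{13}$$

*The augmented operator.* The space $\ker L_u$ has dimension $b_G(M)+1$ and consists of smooth tensors. So we can choose a map $\Pi$ to $\mathbb R^{b_G(M)+1}$ that is injective on $\ker L_u$, and whose components are either $\mu$ or values of components of $h,a,b$ at points outside $Gp$. Put
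$$\tilde L_\varepsilon v=\Big(L_\varepsilon v,\ \ \Pi v,\ \ \varepsilon^{-1/2}\!\int_Ea\Big).$$
By Mayer–Vietoris, $b_G(M')=b_G(M)+1$. So $\tilde L_\varepsilon$ has index $0$, by Lemma 1.

**Claim.** $\|v\|\le C\|\tilde L_\varepsilon v\|$ for small $\varepsilon$, with $C$ independent of $\varepsilon$.

Suppose not. Then there are $\varepsilon_j\to0$ and $v_j$ with $\|v_j\|=1$ and $\|\tilde L_{\varepsilon_j}v_j\|\to0$. By (4), there is $c_0>0$ such that
$$|\mu_j|+\sup\ w^{3/2}\big(|h_j|+|a_j|+w^2|b_j|\big)\ge c_0 \tag{14}$$
for large $j$. Below we pass to subsequences using the Arzelà–Ascoli theorem. By elliptic regularity, the limits are smooth and satisfy the corresponding bounds on all derivatives.

On $M\setminus Gp$, the $v_j$ converge locally to an invariant $v$ with $L_uv=0$ and $\Pi v=0$. Near $Gp$, this limit satisfies the bounds of Lemma 2. So it extends to an element of $\ker L_u$, and $v=0$ by the choice of $\Pi$.

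Hence $\mu_j\to0$. Moreover, the weighted quantity in (14) is at least $c_0/2$ at points $y_j$ with $\sigma_j=w(y_j)\to0$. By invariance, we may assume that the $y_j$ lie in the region attached at $p$. There are two cases.

*Case 1: $\sigma_j/\varepsilon_j$ is bounded.* Then $\varepsilon_j^{3/2}(v_j)^{\varepsilon_j}$ converges locally on $B$ to a nonzero $H$-invariant solution $(h,a,b,0)$ of $L_{u_B}v=0$. It satisfies $h,a=O(r^{-3/2})$ and $b=O(r^{-7/2})$. The last component of $\tilde L_\varepsilon$ gives $\int_Ea=0$. This contradicts Proposition 6(a).

*Case 2: $\sigma_j/\varepsilon_j\to\infty$.* By (11), $\sigma_j^{3/2}(v_j)^{\sigma_j}$ converges, after lifting to $\mathbb R^4\setminus0$, to a nonzero solution of
$$Ph+\omega_0\circ b=0,\qquad a^-+\cdots=0,\qquad b^+=0 .$$
Here the dots are of order zero in $h$. The bounds $h,a=O(r^{-3/2})$ and $b=O(r^{-7/2})$ hold for all $r>0$. By Lemma 2, the solution is smooth on $\mathbb R^4$. The form $b$ is harmonic and decays, so $b=0$. Then $Ph=0$, so $h=0$ by Liouville's theorem for homogeneous constant-coefficient elliptic systems. Then $a$ is harmonic and decays, so $a=0$. This contradiction proves the claim.

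*Conclusion.* By the claim and the index count, $\tilde L_\varepsilon$ has a uniformly bounded inverse. By (12) and (13), the map
$$v\mapsto-\tilde L_\varepsilon^{-1}\big(\Psi(v)-L_\varepsilon v,\ 0,\ 0\big)$$
preserves a ball of radius $C'\varepsilon^{5/3}$ and has Lipschitz constant $O(\varepsilon^{1/6})$ there. Its fixed point $v_\varepsilon$ satisfies $\Psi(v_\varepsilon)=0$, and has size $O(\varepsilon^{1/6})$ on every rescaled ball. By Lemma 1, $u'_\varepsilon=u_\varepsilon+v_\varepsilon$ is a smooth solution. Both convergence statements follow from the size of $v_\varepsilon$.

Finally, identify the bundles $\Lambda^\pm$ of the two metrics by projection. On the rescaled balls, the coefficients of $L_{u'_\varepsilon}$ and $L_\varepsilon$ differ by $O(\varepsilon^{1/6})$. So the two operators differ by $O(\varepsilon^{1/6})$ in norm. Since $L_\varepsilon$ has a uniformly bounded right inverse, $L_{u'_\varepsilon}$ is onto. Thus $u'_\varepsilon$ is regular. ∎

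Because regularity is preserved, the construction can be iterated.

**Proposition 8.** *Let $G$ be a compact abelian group containing $(\mathbb Z/N)^2$ for some $N\ge2$. Let $u$ be a regular $G$-invariant solution on a closed manifold $X$, and let $p$ be a fixed point with $\alpha(p)\ne0$. Suppose that $l+m\ge1$ or $\beta(p)\neq0$. Then $X(k,l,m)$ carries a $G$-invariant non-Einstein solution whose scalar curvature is arbitrarily close to that of $u$.*

*Proof.* Call a smooth fixed point *good* if $\alpha\ne0$ there, and *very good* if also $\beta\neq0$ there. At a good point, $G$ embeds in $U(2)$. Being abelian, it is diagonal in suitable coordinates. Its subgroup $(\mathbb Z/N)^2$ is then the full $N$-torsion of the diagonal torus. So $G$ is admissible for $B_1$ and $B_2$.

We describe three operations. Each produces a regular solution with a very good point, provided the gluing parameters are chosen small enough in turn.

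1. *Adding $\overline{\mathbb{CP}}{}^2$ at a good point.* Glue in $B_1$. By Lemma 3 and the convergence in Theorem 7, the point $q_1$ is very good.

2. *Adding $\mathbb{CP}^2$ at a very good point.* Reverse the orientation and exchange $\alpha$ with $\beta$. Apply operation 1, and reverse back.

3. *Adding $S^2\times S^2$ at a good point.* Glue in $B_2$. Then $q_1$ is very good, and $\beta(q_2)\ne0$. Reverse the orientation and exchange the forms, so that now $\alpha(q_2)\ne0$.

   Take $\xi\neq1$ with $\xi^N=1$. The element $\operatorname{diag}(\xi,1)$ of $G$ lifts at $q_2$ to $(y_0,y_1)\mapsto(y_0,\xi y_1)$, whose fixed set is a 2-plane. In suitable unitary coordinates for $\alpha(q_2)$, this lift is $\operatorname{diag}(1,\xi')$ with $\xi'\ne1$. So the group at $q_2$ is admissible for $B_{EH}$. Glue in $B_{EH}$ and reverse back. The point $q_1$ remains very good.

We must check the topology of operation 3. The operation forms the connected sum with a manifold $Z$. To obtain $Z$, take $B_2\cup\{\infty\}$ and replace the cone at $q_2$ by the disc bundle of Euler number $+2$ over $S^2$. Since $GL^+(4,\mathbb R)$ is connected, the result does not depend on the oriented linear identification used at $q_2$. We may therefore resolve $q_2$ with respect to the complex coordinates $(y_0,\bar y_1)$.

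The diagonal torus then acts on $Z$, and the orbit space is a quadrilateral. Its sides correspond, in order, to $\{y_1=0\}$, the new sphere, $\{y_0=0\}$ and $\{y_2=0\}$. Their isotropy circles, written as weights on $(z_1,z_2)$, are
$$\pm(1,0),\quad\pm(0,1),\quad\pm(1,2),\quad\pm(0,1).$$
These are the orbit data of the Hirzebruch surface $\mathbb F_2$. The weighted orbit space determines the manifold [OR], so $Z\cong\mathbb F_2\cong S^2\times S^2$.

Now apply operation 1 $l$ times, operation 3 $m$ times, and finally operation 2 $k$ times. The resulting solution has a very good point, so it is not Einstein. Each step changes $\lambda$ by an arbitrarily small amount. ∎

## 6. Proofs of the main results

It remains to find starting solutions for Proposition 8.

**The projective plane.** Take the Fubini–Study metric and $G=T^2$. Here $H^1(\mathbb{CP}^2,\Theta)=0$. The first nonzero eigenvalue of $\Delta$ is $s/2$, so (7) holds. By Proposition 6(b), the solution is regular.

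**Products of curves.** For genus $0$, take $\Sigma=S^2$ with the group $G_\Sigma=S^1$ of rotations about an axis. For genus $j\ge1$, take the curve
$$\Sigma:\ y^2=x(x^{2j}-1).$$
Let $G_\Sigma\cong\mathbb Z/4j$ be generated by $(x,y)\mapsto(\xi^2x,\xi y)$, where $\xi=e^{2\pi i/4j}$. This group fixes $(0,0)$ and contains the involution $\iota:(x,y)\mapsto(x,-y)$.

The quotient map is $x^{2j}:\Sigma\to\mathbb{CP}^1$, which is branched over three points. An invariant holomorphic 1-form would descend to a holomorphic 1-form on $\mathbb{CP}^1$. An invariant holomorphic quadratic differential would descend to one with at most three poles, all simple. So both must vanish. By Serre duality,
$$H^1(\Sigma,\mathcal O)^{G_\Sigma}=H^1(\Sigma,\Theta)^{G_\Sigma}=0 .$$
This also holds in genus $0$.

Let $X=\Sigma\times\Sigma'$ and $G=G_\Sigma\times G_{\Sigma'}$. Then $G$ has a fixed point and contains $(\mathbb Z/2)^2$. By the Künneth formula, $H^1(X,\Theta)^G=0$.

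Give the factors invariant metrics of constant Gauss curvatures $K$ and $K'$. We take $K\ne K'$ unless $X=T^4$, and we take $(K,K')=(1,\frac34)$ on $S^2\times S^2$. If $K\neq K'$, then $\rho_0$ vanishes nowhere.

A function $f$ as in (7) is the Hamiltonian of a Killing field. It is therefore a sum of first spherical harmonics on the sphere factors. On a sphere factor of curvature $K$, these have eigenvalue $2K$. Our choices give $6K>2K+2K'=s$ for each such factor, so (7) holds. By Proposition 6(b), the solution is regular.

**Surfaces in $\mathbb{CP}^3$.** Smooth surfaces of a given degree $d\ge5$ are all diffeomorphic. So we may take $X$ to be the zero set of
$$f=x_0^{d-1}x_1+x_1^d+x_2^d+x_3^d,$$
which is smooth. Let
$$G=\{\operatorname{diag}(1,t_1,t_2,t_3):\ t_1=t_1^d=t_2^d=t_3^d\neq0\}.$$
This finite abelian group fixes $[1:0:0:0]\in X$ and contains $(\mathbb Z/d)^2$. By uniqueness, it preserves the Aubin–Yau Kähler–Einstein metric, which has $s<0$.

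For $d\geq 5$, every class in $H^1(X,\Theta)$ comes from varying the polynomial $f$ [KS]. By averaging, every invariant class comes from a polynomial of degree $d$ that transforms by the same character $t_1$ as $f$. In a monomial with this character, the exponents of $x_2$ and $x_3$ lie in $\{0,d\}$. If both are $0$, the exponent of $x_1$ is $1$ or $d$. So only the four monomials of $f$ occur. They span the same space as the polynomials $x_i\partial_if$, which give trivial deformations. Thus $H^1(X,\Theta)^G=0$, and the solution is regular.

**Elliptic surfaces.** Let $\Sigma$ have genus $n-1\ge1$ and let $\Sigma'$ have genus $1$, both chosen as above. The minimal resolution of
$$O=(\Sigma\times\Sigma')/\langle(\iota,\iota)\rangle$$
is a relatively minimal elliptic surface over $\mathbb{CP}^1$, with a section and $2n$ singular fibres of type $I_0^*$. It is therefore diffeomorphic to $E(n)$ [GS].

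The abelian group $G=(G_\Sigma\times G_{\Sigma'})/\langle(\iota,\iota)\rangle$ acts effectively on $O$. It contains $(\mathbb Z/2)^2$, generated by $(1,\iota)$ and a pair of elements of order $4$. The $G$-invariant tensors on $O$ are exactly the $(G_\Sigma\times G_{\Sigma'})$-invariant tensors on $\Sigma\times\Sigma'$. So the product solution is regular on $O$.

The element $(1,\iota)$ fixes every singular point, and lifts there to an involution whose fixed set is a 2-plane. Hence Theorem 7 lets us glue in $B_{EH}$ along the singular orbits, one orbit at a time. At each step, $\alpha$ remains nonzero at the remaining singular points and on the exceptional curves already inserted. We obtain a regular solution on $E(n)$.

One singular point is fixed by $G$, and its lifted group $G_\Sigma\times G_{\Sigma'}$ is abelian. So $G$ has a fixed point on the corresponding exceptional curve, and $\alpha\neq0$ there.

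**Proof of Theorem A.** Apply Proposition 8 with $G=T^2$. Starting from $X=\mathbb{CP}^2$, it gives a solution on $X(k-1,l,0)$ for all $k,l\ge1$. Starting from $X=S^2\times S^2$, where $\beta\ne0$, it gives a solution on $X(0,0,m-1)$ for all $m\ge1$. In both cases the scalar curvature stays positive. ∎

**Proof of Theorem B.** Apply Proposition 8 to the starting solutions above. On products other than $T^4$ we have $\beta(p)\ne0$, so no condition on $l+m$ is needed. ∎

**Proof of Corollary C.** We use the theorems of Freedman, Donaldson and Rokhlin, and the classification of indefinite unimodular forms; see [GS].

(1) If $M$ is non-spin, it is homeomorphic to $b_+\mathbb{CP}^2\#\,b_-\overline{\mathbb{CP}}{}^2$. Theorem A and the Fubini–Study metric give existence in the stated cases. If $M$ is definite, any solution is Einstein. The Hitchin–Thorpe inequality is then strict, because equality on a simply connected manifold occurs only for $K3$ [Be, §6.D]. So $2(2+b_2)>3b_2$, that is, $b_2\le3$.

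(2) Orient $M$ so that $\tau=-16n\le0$. If $n=0$, then $M$ is homeomorphic to $S^4$ or to $m(S^2\times S^2)$. If $n\ge1$, then $\chi=2+16n+2b_+$, and the hypothesis says $b_+\ge4n-1=b_+(E(2n))$. So $M$ is homeomorphic to $E(2n)\#\,m(S^2\times S^2)$ for some $m\ge0$. The round metric and the constructions above give solutions in all these cases.

(3) A non-Einstein solution forces $M$ to be indefinite. On a spin manifold, positive scalar curvature forces $\tau=0$, by Lichnerowicz's theorem. Conversely, the stated conditions make $M$ homeomorphic to a manifold in Theorem A.

(4) By [OR], a closed simply connected 4-manifold with an effective $T^2$-action is a connected sum of copies of $S^4$, $\mathbb{CP}^2$, $\overline{\mathbb{CP}}{}^2$ and $S^2\times S^2$. Since $\mathbb{CP}^2\#(S^2\times S^2)\cong2\,\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$, the indefinite ones are exactly the manifolds in Theorem A. ∎
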